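\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\PA}{\mathrm{PA}}
\newcommand{\eps}{\varepsilon}

\title{Density of Hyperbolicity for Piecewise Affine Homeomorphisms of the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the piecewise affine version of Smale's density conjecture: uniformly hyperbolic maps are open and dense among all piecewise affine homeomorphisms of the two-torus, in the natural $C^1$ topology. No assumption is made on the Jacobian, the orientation or the size of the corners. It follows that an open and dense set of these maps have finitely many sinks and sources, and that every map in the interior of the zero entropy locus is a limit of hyperbolic maps with finite chain recurrent set.
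\end{abstract}

\section{Introduction}

Piecewise affine surface homeomorphisms are a standard model for non-uniformly hyperbolic dynamics. Buzzi \cite{Buzzi} showed that when their entropy is positive, it is approximated by horseshoes and is attained by finitely many ergodic measures. Yildiz \cite{Yildiz} showed that the entropy can nevertheless jump up from zero, at Lozi maps which have segments of neutral periodic points. These results concern measures of large entropy, or special parameters. They do not say what the whole dynamics of a typical map looks like. For diffeomorphisms, the corresponding problem is Smale's density problem \cite{Smale}.

\medskip
\textbf{Question:} \emph{Can every piecewise affine surface homeomorphism be approximated by uniformly hyperbolic ones?}
\medskip

We answer this question affirmatively on the torus. We first describe the setting and what was known.

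\medskip
\emph{Piecewise affine homeomorphisms:} Let $M$ be a flat two-torus. Let $\PA$ be the group of homeomorphisms of $M$ which are affine on each triangle of some finite triangulation. For $f\in\PA$, let $\D f(x)$ be the finite set of linear parts of $f$ on the closed triangles containing $x$, and put
\[
\Gamma(f)=\{(x,A): x\in M,\ A\in \D f(x)\}.
\]
We use the distance
\[
d(f,g)=\sup_x \mathrm{dist}(f(x),g(x))+d_{\mathrm{Hausdorff}}\big(\Gamma(f),\Gamma(g)\big).
\]
On diffeomorphisms this formula gives the $C^1$ topology. On $\PA$ it lets the singular lines move, but it does not let a corner be rounded off. Inversion is continuous for $d$.

\medskip
\textbf{Example:} The Lozi maps are $\mathcal L_{a,b}(x,y)=(1-a|x|+by,\,x)$ with $b\ne0$. The restriction of such a map to a square, however large, extends to an element of $\PA$ on a larger torus. So our results apply to the orbits that stay in the square. The same holds for any piecewise affine homeomorphism of the plane.
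\medskip

In one dimension, hyperbolic maps are $C^r$ dense for every $r$ \cite{KSS}. For piecewise monotone maps, the jumps of entropy were described by Misiurewicz \cite{MisJumps}.

In two dimensions, Misiurewicz \cite{MisLozi} found an open set of Lozi maps with hyperbolic strange attractors. When $|a|<1+|b|$, sinks can coexist with chaos, and even the zero entropy locus is only partly understood \cite{MS,KK}. For surface diffeomorphisms, Newhouse \cite{Newhouse} showed that hyperbolicity is not $C^2$ dense. Pujals and Sambarino showed that in the $C^1$ topology homoclinic tangencies are the only obstruction. We will use the main step of their proof.

\begin{Theorem}[{\cite[Theorem B]{PS}}]\label{PS}
Let $G$ be a $C^2$ diffeomorphism of a compact surface. Let $K\subset\Omega(G)$ be a compact invariant set with a dominated splitting, all of whose periodic points are hyperbolic saddles. Then $K$ is the union of a hyperbolic set and finitely many normally hyperbolic periodic closed curves, on which the return map is conjugate to an irrational rotation.
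\end{Theorem}

Shinohara \cite{Sh} has recently announced a proof of Smale's conjecture for $C^1$ surface diffeomorphisms. That statement does not cover our setting, since a map with a corner is not a $d$-limit of diffeomorphisms. Theorem \ref{PS} does not apply to such a map either. Our result is the following; hyperbolicity is defined in Section \ref{sec:hyp}.

\begin{Theorem}[\textbf{Main Theorem}]\label{main}\
\begin{itemize}
\item[(i)] The hyperbolic maps form an open and dense subset of $\PA$.
\item[(ii)] If every map in a neighborhood of $f\in\PA$ has zero topological entropy, then $f$ is a limit of hyperbolic maps whose chain recurrent set is finite.
\end{itemize}
\end{Theorem}

Thus, after an arbitrarily small perturbation, there are finitely many sinks and sources, and the derivative is uniformly hyperbolic everywhere outside their basins. This includes the orbits which hit the singular lines.

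We take two ideas from the outline in \cite{Sh}, which works with models whose creases are small. The first is to obtain domination by small shears with discontinuous derivative. The second is to raise the expansion near a fold by fine oscillations. We use no statement from \cite{Sh}. Our creases and vertices can be large, so they cannot be smoothed, and small oscillations alone do not raise the expansion. Propositions \ref{nofold} and \ref{fold} deal with these two difficulties. The first cancels the singularities which do not fold by a change of smooth structure. The second combines laminates with a reparametrization of the fast direction.

\section{Hyperbolicity}\label{sec:hyp}

A \emph{marked orbit} of $f\in\PA$ is a sequence $(x_j,A_j)_{j\in\Z}$ in $\Gamma(f)$ with $x_{j+1}=f(x_j)$. Marked segments are defined in the same way. A \emph{block} is a product $A_{j-1}\cdots A_i$. We write $\bar A=A/\sqrt{|\det A|}$, so that $\|\bar A\|=\|\bar A^{-1}\|\ge1$. A \emph{solution} is a sequence of nonzero vectors with $v_{j+1}=\bar A_jv_j$.

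A periodic point is a \emph{sink} if, for some multiple $n$ of its period, all blocks of length $n$ starting at it have norm less than $1$. A \emph{source} is a sink of $f^{-1}$. Let $\Lambda(f)$ be the complement of the basins of all sinks and sources. It is compact and invariant. Sinks and sources persist under perturbation, together with compact parts of their basins. So $\Lambda(g)$ lies in any given neighborhood of $\Lambda(f)$ when $g$ is close to $f$.

\begin{Definition}
The map $f$ is \emph{hyperbolic} if there are $c>0$ and $\kappa>1$ such that every block $T$ of length $n$ of a marked orbit in $\Lambda(f)$ satisfies $\|T\|\ge c\kappa^n$ and $\|T^{-1}\|\ge c\kappa^n$. It is \emph{dominated} if instead $\|\bar T\|\ge c\kappa^n$.
\end{Definition}

We use the word dominated for any compact shift-invariant set $\Sigma$ of sequences $(x_j,A_j)$. By \cite{BG} and \cite{DFLY}, such a set is dominated if and only if it has no bounded solution. In that case there is a continuous invariant splitting $\R e_j\oplus\R s_j$ into a fast and a slow line, with $|e_j|=|s_j|=1$. The fast line depends only on the $A_i$ with $i<j$, and the slow line only on the $A_i$ with $i\ge j$. A block $T$ starting at time $i$ satisfies
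\begin{equation}\label{split}
|Te_i|\ge \|T\|/C,\qquad |Ts_i|\le C/\|T^{-1}\|.
\end{equation}
Let $\ell_j$ be a unit covector vanishing on $s_j$. The top Lyapunov exponent of an invariant probability measure $\nu$ on $\Sigma$ is $\lambda(\nu)=\int\log|A_0e_0|\,d\nu$. It is continuous in $\nu$.

Let $\Sigma_\eps(f)$ be the set of sequences such that $x_j$ is within $\eps$ of $\Lambda(f)$, $x_{j+1}$ is within $\eps$ of $f(x_j)$, and $(x_j,A_j)$ is within $\eps$ of $\Gamma(f)$. As $\eps\to0$, these compact sets decrease to the set of marked orbits in $\Lambda(f)$. A bounded solution can be normalized at a time where it is almost maximal, so bounded solutions pass to limits. Hence, if $f$ is dominated, so is $\Sigma_\eps(f)$ for small $\eps$, and so are all maps near $f$.

Call $f$ \emph{$u$-hyperbolic} if it is dominated and $\lambda(\nu)>0$ for every invariant measure on the marked orbits in $\Lambda(f)$. This means that the fast line is uniformly expanded, and it is again an open condition. A map is hyperbolic exactly when both it and its inverse are $u$-hyperbolic. So hyperbolicity is open.

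\medskip
\textbf{Remark:} A hyperbolic map has finitely many sinks and sources. Otherwise some of these orbits would lie arbitrarily close to $\Lambda(f)$, where all long blocks are of saddle type.
\medskip

Put $|h|=\sup|h-\id|+\Lip(h-\id)$. We say that $g$ is \emph{Lipschitz-close} to $f$ if $g=\varphi\circ f\circ h$ with $|\varphi|$ and $|h|$ small. Then $d(f,g)$ is small. The \emph{valence} of $f$ is at most $m$ if $f$ is affine on the faces of a polygonal subdivision with at most $m$ edges at each vertex. The next lemma is proved in the Appendix.

\begin{Lemma}\label{generic}
Let $f$ be affine on the triangles of a triangulation, and let $S$ be the union of its edges. After an arbitrarily small change of the images of the vertices:
\begin{itemize}
\item[(G1)] $S\cap f^j(S)$ is finite for every $j\ne0$;
\item[(G2)] no orbit meets $S$ at three different times;
\item[(G3)] no block is scalar or has an eigenvalue of modulus one.
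\end{itemize}
If $f$ has valence at most $m$, one can use a triangulation with at most $3m+12$ edges at each vertex.
\end{Lemma}

We call such a map, with its set $S$, \emph{generic}. Its periodic orbits are hyperbolic and avoid $S$, and there are finitely many of each period. Every invariant measure gives zero mass to $S$.

\begin{Lemma}\label{sinks}
If $f$ is generic, every ergodic measure on $\Lambda(f)$ has top exponent $\lambda\ge0$.
\end{Lemma}

\begin{proof}
Otherwise $\int\log\|Df^N\|\,d\nu<0$ for some $N$. Let $L_r(x)$ be the Lipschitz constant of $f^N$ on the ball $B(x,r)$. As $r\to0$ it decreases to $\|Df^N(x)\|$ almost everywhere, so $\int\log L_r\,d\nu<0$ for some $r$. There is then an $f^N$-recurrent point $x\in\Lambda(f)$ at which the Birkhoff sums of $\log L_r$ under $f^N$ tend to $-\infty$. On a small ball around $x$, the Lipschitz constant of $f^{Nk}$ tends to $0$. Some $f^{Nk}$ contracts this ball into itself. Its fixed point is a sink which attracts $x$, a contradiction.
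\end{proof}

\section{Perturbation Techniques}

We need three tools. The first is a version of the topological towers of Bonatti and Crovisier \cite{BC}.

\begin{Lemma}\label{tower}
Let $f\in\PA$, and let $X$ be a compact set containing no periodic point of period at most $11N$. There is a compact polygonal set $B$, also containing no such point, for which $B,f(B),\dots,f^N(B)$ are disjoint and every $x\in X$ has $f^j(x)\in\mathrm{int}\,B$ for some $0\le j\le 11N$.
\end{Lemma}

\begin{proof}
Cover $X$ by finitely many closed squares $V$ with $V,\dots,f^{11N}(V)$ disjoint. We treat them one at a time, starting from $B=\emptyset$.

Enlarge the current $B$ slightly, to a union of tiny squares whose sides have generic positions. An orbit segment with $11N$ steps cannot meet the same side twice. It cannot meet three different sides either, since this is three affine equations in two unknowns with generic constant terms. So it meets $\partial B$ at most twice.

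Let $V'$ be the compact set of $x\in V$ with $f^j(x)\notin\mathrm{int}\,B$ for $0\le j\le11N$. For $x\in V'$, one of the five times $t=2N,4N,\dots,10N$ satisfies $f^{t+i}(x)\notin B$ for all $|i|\le N$. Cover $V'$ by the interiors of finitely many small squares $Q$, each with one such time $t(Q)$, and add the sets $f^{t(Q)}(Q)$ to $B$. Two of the times $t(Q)$ never differ by a number in $\{1,\dots,N\}$, so the iterates remain disjoint.
\end{proof}

The second tool prevents cancellation between two consecutive blocks.

\begin{Lemma}\label{kick}
There is a constant $c_0>0$ with the following property. Let a compact set $Z$ be covered by finitely many open sets $O_i$. Suppose each $O_i$ is assigned at most $m$ pairs $(P,F)$ of matrices of determinant $\pm1$. Let $0<\eps<1/10$ and $b=c_0\eps/m$. Then there is $h\in\PA$ of valence at most $6$ with $\Lip(h-\id)\le\eps$, arbitrarily $C^0$-close to $\id$ and supported arbitrarily close to $Z$, such that the following holds. For all $x\in Z$ and $H\in\D h(x)$, there is $O_i$ containing $x$ and $h(x)$ whose pairs all satisfy
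\begin{equation}\label{kickeq}
\max\left(\frac{|P^{-1}v|}{\|P\|},\ \frac{|F\bar Hv|}{\|F\|}\right)\ge b|v|\qquad\text{for all }v\in\R^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Take a regular triangulation of small mesh $\eta$. Assign to each triangle meeting $Z$ a set $O_i$ which contains its $\eta$-neighborhood. Move the vertices of these triangles by independent random vectors, uniform in a disc whose radius is a small constant times $\eps\eta$. This defines $h$.

For a pair $(P,F)$, let $u$ and $s$ be unit vectors most contracted by $P^{-1}$ and by $F$. On a given triangle, $\det(Hu,s)$ is an affine function of the three random vectors, and its law has density at most $C/\eps$. So the probability that $|\det(Hu,s)|<10b$ for one of the $m$ pairs is at most $20Cc_0$. Each triangle shares a vertex with at most $12$ others. If $c_0$ is small, the Lov\'asz local lemma \cite{AS} gives a choice for which none of these events occurs.

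Let $|v|=1$. If $|\det(v,u)|\ge b$, then $|P^{-1}v|\ge b\|P\|$. Otherwise $v$ is within $2b$ of $\pm u$. Then $|\det(\bar Hv,s)|\ge b$, and so $|F\bar Hv|\ge b\|F\|$.
\end{proof}

The third tool spreads a large perturbation along an orbit, as in Pugh's closing lemma.

\begin{Lemma}\label{spread}
Let $(x_j,A_j)$ belong to a dominated set $\Sigma$. Let $V=\id+u\,e_0$ be a $K$-bi-Lipschitz map of the plane which is increasing on the lines parallel to $e_0$ and is the identity outside a set $D$. Put $T_j=A_{-1}\cdots A_{-j}$. Then $V=J_1\circ\dots\circ J_N$, where each $J_j$ is the identity outside $D$, moves points parallel to $e_0$, and satisfies
\[
\Lip(T_j^{-1}J_jT_j-\id)\le C(K,\Sigma)/N .
\]
The same holds for the slow direction, with time reversed.
\end{Lemma}

\begin{proof}
The maps $V^t=\id+tu\,e_0$, $0\le t\le 1$, are uniformly bi-Lipschitz. Their $N$ increments $V^{(i+1)/N}\circ(V^{i/N})^{-1}$ have the form $\id+u_ie_0$ with $\Lip(u_i)\le C/N$. Conjugating by $T_j$ multiplies this bound by at most $\|T_j\|\,|T_j^{-1}e_0|$, which is bounded by \eqref{split}.
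\end{proof}

Suppose that $f$ is affine, with linear parts $A_{-N},\dots,A_{-1}$, on disjoint sets $f^{-N}(D),\dots,f^{-1}(D)$. Let $h=f^{-j}J_jf^j$ on $f^{-j}(D)$ and $h=\id$ elsewhere. Then $\Lip(h-\id)\le C/N$, and $(f\circ h)^N=V\circ f^N$ on $f^{-N}(D)$. We say that $V$ has been \emph{spread} over the preceding $N$ steps. A map along the slow direction is spread over the following $N$ steps.

\section{Density of domination}

We first remove all tangencies. This can be done in a finer topology than that of the Main Theorem.

\begin{Theorem}\label{dom}
Every $f\in\PA$ is arbitrarily Lipschitz-close to a dominated map.
\end{Theorem}

In this section $L$ bounds $\|\bar A\|$ for all the maps that occur. The proof of the first lemma follows an idea in \cite[Section 7.1]{Sh}.

\begin{Lemma}\label{large}
For every $K\ge1$ there are generic maps $g$, arbitrarily Lipschitz-close to $f$, such that every marked orbit in $\Lambda(g)$ has a block $T$ with $\|\bar T\|>K$.
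\end{Lemma}

\begin{proof}
We may assume that $f$ is generic. Take $N$ much larger than $K^5$. Let $Y$ be the set of periodic points of period at most $22N$, and $U$ a small neighborhood of $Y$. Apply Lemma \ref{tower} with height $2N$ to $M\setminus U$. Let $P$ range over the components of $\mathrm{int}\,B\setminus\bigcup_{j=0}^{2N}f^{-j}(S)$.

Let $X$ be the complement of the basins of the sinks and sources in $Y$. By (G2), every forward orbit in $X$ either visits some $P$ or converges to a saddle in $Y$. By compactness there is a compact set $P'\subset\bigcup P$ such that, within a bounded time, every orbit in $X$ enters $\mathrm{int}\,P'$ or has a block near a saddle with $\|\bar T\|>2K$.

Let $T_j$ be the derivative of $f^j$ on $P$. If $\|\bar T_j\|>2K$ for some $j\le 2N$, we do nothing over $P$. Otherwise, take a smooth function $0\le\psi\le 1$ supported in $P$ and equal to $1$ near $P'\cap P$. For $0\le j<2N$ put
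\[
R_j(x,y)=\Big(x+\frac{20K^3}{N}\,\psi(x,y)\,\frac{\sin(ky+\alpha_j)}{k},\ y\Big),
\]
where $\alpha_j=0$ for $j<N$ and $\alpha_j=\pi/2$ for $j\ge N$. Let $h=f^jR_jf^{-j}$ on $f^j(P)$, and $h=\id$ elsewhere. For large $k$ we have $|h|\le 100K^5/N$. Along an orbit of $f\circ h$ starting in $P'$, the next two blocks of length $N$ are
\[
T_N\begin{pmatrix}1&20K^3\cos ky\\0&1\end{pmatrix}
\quad\text{and}\quad
T_{2N}\begin{pmatrix}1&-20K^3\sin ky\\0&1\end{pmatrix}T_N^{-1}.
\]
One of them has normalized norm at least $5K/\sqrt2>2K$.

Replace $h$ by a fine piecewise affine interpolation and make the result generic. The new map $g$ is arbitrarily $C^0$-close to $f$, and arbitrarily Lipschitz-close to $f$ near $Y$. So $\Lambda(g)$ is close to $X$, and the estimates above apply to it.
\end{proof}

Say that a marked segment $(x_j,A_j)_{|j|\le n}$ has property $(Q_n)$ if all its solutions satisfy $\max_{|j|\le n}|v_j|>2|v_0|$. If all segments of a marked orbit have $(Q_n)$, then the orbit has no bounded solution. The next lemma extends this property to segments which cross a bad set only once.

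\begin{Lemma}\label{remove}
Given $n,m,L,\eps$, there is $n'$ with the following property. Let $f$ have valence at most $m$. Suppose $(Q_n)$ holds for all marked segments avoiding two open sets $O_0$ and $O$, and let $W$ be a neighborhood of $\overline O$. Then there is $g=\varphi\circ f\circ h$, of valence at most $3m+18$, such that $(Q_{n'})$ holds for all marked segments of $g$ which avoid $O_0$ and meet $W$ at most once. Here $|\varphi|$ is arbitrarily small, $|h|\le\eps$, and $h$ is supported in $W$ and arbitrarily $C^0$-close to $\id$.
\end{Lemma}

\begin{proof}
Applying $(Q_n)$ twice gives $(Q_{2n})$ with $4$ in place of $2$. Decrease $\eps$, in terms of $n$ and $L$ only. Then every $g$ as in the statement has $(Q_{2n})$ on segments avoiding $O_0\cup O$, because their matrices are within $C\eps$ of those of such a segment of $f$.

Choose $\varphi$ so that $\varphi\circ f$ is generic. By (G2), each of its orbits has at most $m'=(3m+12)^2$ markings. Let $b=c_0\eps/m'$, and choose $N$ with $2^{2-\lfloor N/2n\rfloor}<bL^{-2n}$. To each $x\in\overline O$ assign the at most $m'$ pairs formed by a normalized block of length $N$ ending at $x$ and one starting at $x$. The blocks at points near $x$ are among these. Lemma \ref{kick}, with $Z=\overline O$, gives $h$. Put $n'=2N+4n$.

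Suppose that a segment as in the statement has a solution with $|v_0|=1$ and $|v_j|\le2$ for $|j|\le n'$. Then $x_t\in O$ for some $|t|\le2n$, and $|v_t|\ge L^{-2n}$. This is the only visit to $W$. So \eqref{kickeq} gives $\max|v_{t\pm N}|\ge bL^{-2n}$. On the other hand, starting from time $t\pm N$ we can apply $(Q_{2n})$ at least $\lfloor N/2n\rfloor-1$ times without reaching $t$. This gives $|v_{t\pm N}|\le 2^{2-\lfloor N/2n\rfloor}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dom}]
Fix a small $\eps>0$, and put $b=c_0\eps$ and $K=2/b$. By Lemma \ref{large} and compactness, we may assume that $f$ is generic and that every marked segment of length $N$ close to $\Lambda(f)$ has a block with $\|\bar T\|>K^4$. This remains true when $N$ is increased.

Let $Y$ be the set of periodic points of period at most $11N$, and $U$ a small neighborhood of $Y$. For large $N$ there is an open set $O_0$ with the following properties:
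\begin{itemize}
\item its closure lies in the basins of the sinks and sources in $Y$;
\item it contains the components of $U$ around these sinks and sources;
\item its complement is close enough to $\Lambda(f)$ for the property above to hold.
\end{itemize}
Apply Lemma \ref{tower} to $M\setminus U$. Refine the triangulation so that $\partial B\subset S$, and make $f$ generic again. Everything arranged so far is stable under this small change.

\medskip
\emph{Step 1: Orbits far from $S$.} A segment which avoids $O_0$ and $B$ stays near one saddle in $Y$, except during its last $11N$ steps. So there is $n_1$ such that these segments have $(Q_{n_1})$. There is also $N'\ge N$ such that every block of length $N'$ which avoids $O_0$, and meets $B$ at most at its ends, has normalized norm greater than $K'=4KL^{n_1}$.

Consider a segment avoiding $O_0$ and $S$. Call its visits to $B$ \emph{stops}. Suppose that two consecutive visits are at most $N'$ apart and that the block between them has normalized norm at most $K$. This block contains a sub-block of normalized norm greater than $K^4$. So some initial part of it has normalized norm greater than $K^2$, and the remaining part then has normalized norm greater than $K$. Add a stop at the end of the first such initial part.

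Each stop now has a \emph{past block} and a \emph{future block}. Each of these either runs to the adjacent stop and has normalized norm greater than $K$, or has length $N'$ and normalized norm greater than $K'$. The stops and their blocks are determined by the triangles visited within time $2N'$.

Write $E^\delta$ for the open $\delta$-neighborhood of a set $E$. Let $Z$ be the compact set of stops whose orbit avoids $O_0\cup S^{\delta/2}$ during this time. The blocks are locally constant on $Z$. Apply Lemma \ref{kick} with $m=1$, and put $g_1=f\circ h$. When $h$ is $C^0$-small, a segment of $g_1$ avoiding $O_0\cup S^\delta$ visits the same triangles as a segment of $f$, and away from its ends $h$ acts only at its stops.

We claim that these segments have $(Q_n)$, for some $n$ independent of $\delta$. Suppose $|v_0|=1$ and $|v_j|\le2$ for $|j|\le n$. There is a stop $t$ with $|t|\le n_1$, and there $|v_t|\ge L^{-n_1}$. By \eqref{kickeq}, the norm grows across the past block or across the future block. The block cannot be of the second kind, since $bK'L^{-n_1}>2$. So the norm is multiplied by at least $bK=2$ at an adjacent stop. Repeating this a bounded number of times gives a norm greater than $2$, and proves the claim. The valence of $g_1$ is also bounded independently of $\delta$.

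\medskip
\emph{Step 2: Orbits near $S$.} Let $n'$ be given by Lemma \ref{remove} for this $n$ and this valence. Let $n''$ be given by a second application, with $n'$ in place of $n$ and with the new valence. Neither depends on $\delta$. The set
\[
E=\{x\in S: f^j(x)\in S\text{ for some }1\le j\le 2n'\}
\]
is finite by (G1), and no orbit meets it twice by (G2). Choose $\delta'$ so that no segment with $2n''$ steps, of a map $C^0$-close to $f$, meets $E^{2\delta'}$ twice. Then choose $\delta$ so that any such segment with $2n'$ steps which meets $S^{2\delta}$ twice also meets $E^{\delta'}$.

Apply Lemma \ref{remove} to $g_1$, with $O=S^\delta$ and $W=S^{2\delta}$. The resulting map $g_2$ has $(Q_{n'})$ on segments avoiding $O_0\cup E^{\delta'}$. Apply the lemma to $g_2$, with $O=E^{\delta'}$ and $W=E^{2\delta'}$. The resulting map $g_3$ has $(Q_{n''})$ on all segments avoiding $O_0$.

The three maps $h$ are arbitrarily $C^0$-small and are supported away from $Y$. Hence $\Lambda(g_3)\cap O_0=\emptyset$. So there is no bounded solution over $\Lambda(g_3)$, and $g_3$ is dominated.
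\end{proof}

\section{Density of hyperbolicity}

It remains to remove the zero exponents. Fix a generic dominated map $f$, and $\eps_0>0$ such that $\Sigma=\Sigma_{\eps_0}(f)$ is dominated. Let $X$ be the closed $\eps_0$-neighborhood of $\Lambda(f)$. All the piecewise affine maps $g$ below are close enough to $f$ that $\Lambda(g)\subset X$ and their marked orbits in $X$ belong to $\Sigma$.

Let $\omega,\omega'\in\Sigma$ have the same matrices outside a time interval $[i,j)$, and blocks $T,T'$ on it. They have the same $e_i$ and the same $\ell_j$. Put
\[
\rho(\omega',\omega)=\frac{\ell_j(T'e_i)}{\ell_j(Te_i)} .
\]
This number is nonzero, since $T'e_i$ lies in the fast line of $\omega'$. It does not change if the interval is enlarged, and $\rho(\omega'',\omega)=\rho(\omega'',\omega')\rho(\omega',\omega)$.

\begin{Definition}
A point $p$ is a \emph{fold point} if there are two marked orbits $\omega,\omega'$ of $f$ in $X$ with $x_0=p$, which differ only at time $0$ and satisfy $\rho(\omega',\omega)<0$.
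\end{Definition}

The set $\mathcal F$ of fold points is a compact subset of $S$. If an orbit in $X$ avoids $\mathcal F$, then $\rho>0$ for any two of its markings, because we can pass from one to the other by changing one matrix at a time.

We first treat the measures which stay away from the folds.

\begin{Proposition}\label{nofold}
Let $\mathcal H$ be an open neighborhood of $\mathcal F$. There are generic maps $g$, arbitrarily Lipschitz-close to $f$, such that every invariant measure on $\Lambda(g)$ with $\lambda\le0$ gives positive mass to $\mathcal H$.
\end{Proposition}

\begin{proof}
Let $\Lambda'$ be the set of points whose $f$-orbit lies in $X\setminus\mathcal H$. The plan is to make the map smooth near $\Lambda'$, for a new smooth structure on $M$.

We will use the following factorization twice. Let $F$ and $\tilde F$ be $K$-bi-Lipschitz planar maps which agree outside a bounded set $D$. Suppose that, for a unit vector $e$ and a unit covector $\ell$, both $\ell\circ F$ and $\ell\circ\tilde F$ increase along $e$ with slope at least $c>0$. Solving $\ell\circ F\circ V_1=\ell\circ\tilde F$ on each line parallel to $e$ gives
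\begin{equation}\label{factor}
\tilde F=V_2\circ F\circ V_1 .
\end{equation}
Here $V_1$ moves points parallel to $e$ and is the identity outside $D$. The map $V_2$ moves points parallel to $\ker\ell$ and is the identity outside $F(D)$. Their bi-Lipschitz constants depend only on $K$ and $c$.

\medskip
\emph{Step 1: The edges.} Take $N$ large. Let $E\subset S$ be the finite set consisting of the vertices and the points which meet $S$ again within time $2N+1$, forward or backward. If the orbit of a point of $E$ meets $S$ at another point, add that point to $E$ as well. The components $\sigma$ of $S\setminus E$ are open segments. The segments $f^j(\sigma)$ with $|j|\le N$ are pairwise disjoint, and they avoid $S$ for $j\ne0$.

Consider a segment $\sigma$ whose closure contains a point $p\in\Lambda'$. Let $\tau$ and $\xi$ be coordinates along and across $\sigma$. Near $\sigma$ we have $f=f_0+a\max(\xi,0)$, with $f_0$ affine and $a\in\R^2$. Put
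\[
f_1=f_0+a\,w(\tau)\,\chi\big(\xi/w(\tau)\big).
\]
Here $\chi$ is smooth and convex, and equals $\max(t,0)$ for $|t|\ge1/2$. The function $w$ is smooth and positive on $\sigma$ and tends to $0$ at its ends, and $w,w'$ are very small. So $f_1$ differs from $f$ only in the thin lens $D=\{|\xi|<w(\tau)\}$. It is a homeomorphism which is smooth near $\sigma$, and its derivative is close to the segment joining the two linear parts of $f$. If the lenses are thin enough, their iterates for $|j|\le N$ are disjoint and avoid $S$ for $j\ne0$.

The linear parts along $f^j(D)$, $0<|j|\le N$, belong to a marked orbit with $x_0=p$. Take $e=e_0$ and $\ell=\pm\ell_1$ from that orbit. Since $p\notin\mathcal F$, both $\ell\circ f$ and $\ell\circ f_1$ increase along $e$, with slope bounded below in terms of $\Sigma$ only. So \eqref{factor} gives $f_1=V_2\circ f\circ V_1$ on $D$, with constants independent of $N$. Spread $V_1$ over the preceding $N$ steps and $V_2$ over the following $N$ steps.

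Doing this for all such $\sigma$ gives a map $g_1=f\circ h_1$ with $|h_1|\le C/N$, such that $g_1^{2N+1}=f_1^{2N+1}$ on each $f^{-N}(D)$. Put $\Theta=f_1^j\circ g_1^{-j}$ on $f^{j-N}(D)$ for $0\le j\le2N$, and $\Theta=\id$ elsewhere. Then $\Theta$ is bi-Lipschitz and $\Theta\circ g_1=f_1\circ\Theta$. Give $M$ the smooth structure pulled back by $\Theta$. Near $\Lambda'$, the map $g_1$ is now a $C^\infty$ diffeomorphism except at the points of $E$.

\medskip
\emph{Step 2: The points of $E$.} Finitely many orbits in $\Lambda'$ meet $E$. On each of them choose a segment $v,\dots,f^n(v)$ which contains all visits to $S$, with $N+2$ further steps at each end. If the lenses are thin, this is also an orbit segment of $g_1$ and of $f_1$, and $F=g_1^n=f_1^n$ near $v$. The map $F$ is bi-Lipschitz, and it is a smooth diffeomorphism away from $v$.

All markings of this orbit have the same $e=e_0$ and $\ell=\ell_n$. Since the orbit avoids $\mathcal F$, we may choose the sign of $\ell$ so that $\ell(Te)\ge 2c>0$ for all of its blocks $T$ on $[0,n)$. The derivative of $F$ is close to the convex hull of these blocks. So $\ell\circ F$ increases along $e$ with slope at least $c$.

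Use coordinates in which $e$ is horizontal in the source and $\ell$ is the first coordinate in the target. Then $F=F_2\circ F_1$, where $F_1$ changes only the first coordinate and $F_2$ only the second. Each is strictly monotone in the coordinate it changes, with slope bounded away from zero, and each is smooth away from one point. Mollify these two scalar functions near that point, using a cutoff. This gives a smooth diffeomorphism $\tilde F$, equal to $F$ outside an arbitrarily small disc. Its bi-Lipschitz constant and its slope along $e$ are controlled independently of the disc and of the thickness of the lenses.

Apply \eqref{factor}, and spread $V_1$ and $V_2$ over $N'$ steps before $v$ and after $f^n(v)$. We choose $N'$ first, then the lenses, then the discs. In this way the new towers are disjoint from $S$, from the old towers and from each other. Call the resulting map $g_2=f\circ h$. The number $|h|$ is as small as we wish.

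On a small disc around $f^{-N'}(v)$, the map $g_2^{n+2N'}=f^{N'}\circ\tilde F\circ f^{N'}$ is smooth. Each single step is smooth near the boundaries of the iterates of this disc. So we can transport the smooth structure of the disc to these iterates by $g_2$.

We obtain a smooth structure on $M$ in which $g_2$ is a $C^\infty$ diffeomorphism near a compact neighborhood $X'\subset M$ of $\Lambda'$. The set $X'$ does not depend on the lenses or the discs. The new structure is bi-Lipschitz equivalent to the standard one. There is a finite union $Z$ of Lipschitz arcs outside which the two structures agree and $g_2$ is smooth for both. We include $h^{-1}(S)$ in $Z$. Taking all perturbations $C^0$-small, we may assume that every orbit which stays in $X\setminus\mathcal H$ lies in $X'$.

\medskip
\emph{Step 3: Hyperbolicity of the smooth model.} The towers and $Z$ lie in an arbitrarily thin neighborhood of finitely many iterates of $S$. By (G2), there is an open set $O$, with closure disjoint from them, which every orbit of a map $C^0$-close to $f$ visits with bounded gaps. Consider $g'=\varphi\circ g_2$, where $\varphi$ is a $C^\infty$ diffeomorphism close to $\id$ and equal to $\id$ outside $O$. For a residual set of $\varphi$, the orbits of $g'$ in $X'$ have the following properties.
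\begin{itemize}
\item[(a)] Periodic orbits are hyperbolic and avoid $Z$.
\item[(b)] No orbit meets $Z$ infinitely often.
\item[(c)] There is no normally hyperbolic periodic curve with irrational rotation number.
\end{itemize}
Property (a) follows from the usual Kupka--Smale argument, since every periodic orbit meets $O$ and $Z$ has zero area.

For (b), fix times $0<i<j$ with large gaps. The existence of a segment with $x_0,x_i,x_j\in Z$ is a closed condition on $\varphi$. By (a) we may assume that such a segment is not periodic. Insert independent local translations $t_1,t_2\in\R^2$ at a visit to $O$ in each gap. Near the given segment, $(t_1,t_2)$ is a Lipschitz function of $(x_0,x_i,x_j)\in Z^3$. So the bad parameters have dimension at most $3$ in $\R^4$. Finitely many such perturbations remove all these segments.

For (c), such a curve has zero tangential exponent, so it is $C^\infty$. A small push along the curve inside $O$ changes its rotation number. We can therefore create a hyperbolic periodic point on it, and this point persists. Countably many isolating annuli account for all such curves.

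Fix such a $\varphi$, and let $\mu$ be an ergodic measure of $g'$ in $X'$. By (b), $\mu(Z)=0$. So the exponents of $\mu$ are the same in the two structures. Domination also holds in the new structure, almost everywhere with uniform constants and hence on $\mathrm{supp}\,\mu$. By the smoothing theorem for surfaces \cite{Munkres}, $g'$ agrees near $X'$ with a diffeomorphism of the whole torus. If $\mu$ is not periodic, Theorem \ref{PS}, together with (a) and (c), shows that $\mathrm{supp}\,\mu$ is a hyperbolic set. In all cases, either $\lambda(\mu)>0$ or $\mu$ is carried by a sink disjoint from $Z$.

\medskip
\emph{Step 4: Return to piecewise affine maps.} Replace $\varphi$ and $h$ by their interpolations on finer and finer regular meshes, and make the results generic. We get maps $\tilde g_k\in\PA$, Lipschitz-close to $f$, which converge uniformly to $g'$. Their derivatives converge uniformly on compact sets disjoint from $Z$.

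Suppose that each $\tilde g_k$ has an invariant measure on $\Lambda(\tilde g_k)$ with $\lambda\le0$ and with no mass on $\mathcal H$. A limit of these measures on $\Sigma$ projects to a $g'$-invariant measure on $X'$. It gives no mass to $Z$, so its matrices are the derivatives of $g'$, and it has $\lambda\le0$. By Step 3 it gives positive mass to a sink of $g'$. But a fixed neighborhood of this sink is disjoint from $\Lambda(\tilde g_k)$ for large $k$. This is a contradiction, so some $\tilde g_k$ has the required property.
\end{proof}

We now increase the expansion near the folds. A fold lets us lengthen a curve while moving its points arbitrarily little. The next lemma distributes this extra length evenly.

\begin{Lemma}\label{laminate}
Let $\omega=(x_j,A_j)$ be a marked orbit of $f$ in $X$ with $x_0\in\mathcal F$, and let $0<\eps<\eps_0$. There are $m\ge1$, $\beta>0$, piecewise affine homeomorphisms $\Psi_{-m},\dots,\Psi_{m-1}$ of $\R^2$, and a diffeomorphism $V$ of $\R^2$ moving points parallel to $e=e_{-m}$, with the following properties. Write $T_j=A_{j-1}\cdots A_{-m}$.
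\begin{itemize}
\item[(a)] These maps commute with the translations of a square lattice having $e$ as a generator. The $\Psi_j$ are supported in a common periodic family of disjoint squares.
\item[(b)] Every linear part of $T_{j+1}\Psi_jT_j^{-1}$ is within $\eps$ of $\D f(x_j)$.
\item[(c)] Every product $J$ of one-sided derivatives of $V,\Psi_{-m},\dots,\Psi_{m-1}$ along the successive images of a point satisfies
\[
|\ell_m(T_mJe)|>(1+\beta)\,|\ell_m(T_me)| .
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Two markings of this orbit have negative ratio $\rho$. So one of them, say $\omega'=(x_j,A'_j)$, has $\rho(\omega',\omega)<0$. Choose $m$ so that $\omega$ and $\omega'$ agree outside $[-m,m)$.

The linear parts of $f$ on two adjacent triangles differ by a matrix $a\otimes n$ of rank at most one. For small $t>0$ put
\[
u(p)=\max\Big(0,\ \min(1+n\cdot p,\ 1-t\,n\cdot p)-t\,|n^\perp\!\cdot p|\Big).
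\]
This function has compact support. Its gradient is within $O(t)$ of $0$ or of $n$, and the second case occurs on an open set. So if $A$ is close to the first linear part, then $p\mapsto Ap+u(p)a$ is a homeomorphism whose linear parts are close to one of the two. This is a simple laminate; see \cite{MullerSverak}.

Rescale this construction and repeat it inside the open set just obtained, moving from triangle to triangle around $x_j$ until $A'_j$ is reached. Do this for $j=-m,\dots,m-1$ in turn, each time inside the image of the last open set. We get compactly supported maps $\Psi_j$ satisfying (b), and an open set on which the derivative at every step $j$ is arbitrarily close to $A'_j$.

Let $\Psi=\Psi_{m-1}\circ\dots\circ\Psi_{-m}$, and use coordinates $(x,y)$ with $e=(1,0)$. The function
\[
\gamma=\ell_m(T_m\,D\Psi\,e)/\ell_m(T_me)
\]
is negative on that open set. Replace the $\Psi_j$ by a $\Z^2$-periodic family of disjoint rescaled copies, placed so that every horizontal line meets the set where $\gamma<0$. Since $\Psi-\id$ is periodic, $\int_0^1\gamma\,dx=1$ on every horizontal line. Hence $\int_0^1|\gamma|\,dx>1$.

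Let $\gamma_*(p)$ be the minimum of $|\gamma|$ over all choices of one-sided derivatives. It is lower semicontinuous. It is positive, because by (b) all these choices give sequences in $\Sigma$. It equals $|\gamma|$ almost everywhere on each horizontal line, since the two derivatives at an edge agree along that edge.

Write $\gamma_*$ as an increasing limit of smooth positive periodic functions. By compactness in $y$, one of them, $w$, satisfies $I(y):=\int_0^1w\,dx>1+\beta$ for all $y$ and some $\beta>0$. Define $V$ by
\[
V^{-1}(x,y)=\Big(\frac1{I(y)}\int_0^xw(t,y)\,dt,\ y\Big).
\]
Then $DV(p)e=\big(I(y)/w(V(p))\big)e$. Since $\gamma_*\ge w$, this gives (c).
\end{proof}

\begin{Proposition}\label{fold}
The map $f$ is a limit of $u$-hyperbolic maps.
\end{Proposition}

\begin{proof}
Fix a small $\eps>0$. The conclusions of Lemma \ref{laminate} remain true for sequences in $\Sigma$ close to $\omega$, after a small rotation which matches their fast direction. By compactness, finitely many choices of $(\Psi_j,V)$ serve for a neighborhood in $\Sigma$ of all marked orbits with $x_0\in\mathcal F$. We may use a common $m$ and a common $\beta$.

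Choose a neighborhood $\mathcal H$ of $\mathcal F$ so small that, for all $g$ close to $f$, these choices serve for every marked orbit of $g$ in $X$ with $x_0\in\mathcal H$. Take such a $g$ from Proposition \ref{nofold}. From now on $S$ denotes the union of its edges.

Choose $N$ so that spreading any of the maps $V$ over $N$ steps costs less than $\eps$. Choose $R\gg N+m$ so that changing the matrices at times $|j|>R$ has little effect on $e_{-m-N}$ and $\ell_m$. We need the effect to be small enough that the inequality in Lemma \ref{laminate}(c) survives, after $\beta$ is halved. Put $\beta'=\log(1+\beta/2)$.

\medskip
\emph{Step 1: Where to perturb.} Let $\mathcal N$ be the compact set of invariant measures on $\Lambda(g)$ with $\lambda\le0$. By Lemma \ref{sinks}, their ergodic components have $\lambda=0$. By (G3) these measures have no atoms. Each of them gives positive mass to $\mathcal H$.

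We construct an open polygonal set $P\subset\mathcal H$, with small components, such that:
\begin{itemize}
\item the sets $g^j(P)$, $|j|\le R$, are disjoint and avoid $S$;
\item $\partial P$ has zero mass for every invariant measure of $g$;
\item $\nu(P)>0$ for every $\nu\in\mathcal N$.
\end{itemize}
Remove from $\mathcal H$ the iterates $g^j(S)$ with $|j|\le R$, and the periodic points of period at most $2R$. Cover the rest by a sequence of small open squares $Q_i$, each with the first property. Choose their sides to contain no periodic point and not to be parallel to an eigenvector of any block, which is possible by (G3). Such a side meets each of its iterates in a finite set, so it is null for all invariant measures. Put
\[
P_i=Q_i\setminus\bigcup_{l<i}\ \bigcup_{|j|\le2R}g^j(\overline{P_l}).
\]
Every $\nu\in\mathcal N$ gives positive mass to some $P_i$. By compactness, a finite union $P$ of the $P_i$ has all three properties.

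Now consider the inequality
\begin{equation}\label{gain}
\lambda(\nu)+\beta'\nu(P)>0 .
\end{equation}
It holds for every invariant measure on $\Lambda(g)$, and for the measures on sources. It also holds for the measures on all but finitely many sinks in $X$, since a limit of measures on distinct sinks is carried by $\Lambda(g)$ and $\nu\mapsto\nu(P)$ is lower semicontinuous. Remove from $P$ small closed polygonal neighborhoods of the exceptional sinks, contained in their basins and with null boundaries. This does not change the mass of $P$ for any other ergodic measure.

\medskip
\emph{Step 2: The perturbation.} For each component $P'$ of $P$ which contains a point whose orbit lies in $X$, fix a marked orbit through that point. Take the corresponding maps $\Psi_j$ and $V$, rescaled by the factor $1/k$ and placed on $g^{-m}(P')$.

Keep only those squares of the $\Psi_j$ which lie in $g^{-m}(P')$, and insert $g^{j+m}\Psi_jg^{-j-m}$ on $g^j(P')$ for $-m\le j<m$. Multiply $V-\id$ by a cutoff which vanishes near the boundary of $g^{-m}(P')$ and equals $1$ at distance $k^{-1/2}$ from it. Spread the result over the preceding $N$ steps, and replace the increments by very fine piecewise affine interpolations.

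This defines $g_k=g\circ h_k\in\PA$. The maps $h_k$ preserve the levels of the towers and converge uniformly to $\id$. By Lemma \ref{laminate}(b) and the choice of $N$, we have $d(f,g_k)\le C\eps$ for large $k$. In particular $g_k$ is dominated.

\medskip
\emph{Step 3: The exponents.} Suppose that for every $k$ there is an invariant measure $\nu_k$ on the marked orbits in $\Lambda(g_k)$ with $\lambda(\nu_k)\le0$. In each of these orbits, delete the factors coming from $h_k$. This gives a measure $\nu'_k$ on $\Sigma$. Passing to a subsequence, $\nu'_k$ converges to an invariant measure $\nu$ on the marked orbits of $g$ in $X$.

Restore the deleted factors, one passage through a tower at a time. All the intermediate sequences belong to $\Sigma$. Each restoration multiplies the growth of a long block by the corresponding $|\rho|$. If the passage is outside a shrinking neighborhood of the boundaries of the levels, then $|\rho|\ge e^{\beta'}$, by Lemma \ref{laminate}(c) and the choice of $R$. The remaining factors can be restored one matrix at a time, each at a bounded cost. Their frequency tends to $0$, since $\nu(\partial P)=0$. Therefore
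\[
0\ge\liminf\lambda(\nu_k)\ge\lambda(\nu)+\beta'\nu(P).
\]

The maps $h_k$ equal $\id$ near the exceptional sinks. So $\Lambda(g_k)$ avoids a fixed neighborhood of them, and $\nu$ gives them no mass. Almost every ergodic component of $\nu$ then satisfies \eqref{gain}, a contradiction. Hence some $g_k$ is $u$-hyperbolic.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]\ \par
\emph{(i) Hyperbolic maps are open and dense:} Domination is open, and it is dense by Theorem \ref{dom}. So generic dominated maps are dense. By Proposition \ref{fold}, the open set of $u$-hyperbolic maps is dense. Its image under inversion is also open and dense. The intersection of these two sets is the set of hyperbolic maps.

\medskip
\emph{(ii) The interior of the zero entropy locus:} By (i) we may assume that $f$ is hyperbolic and generic, with small triangles. Let $\theta<1$ be a rate of contraction for the splitting which is valid near $f$. Code the orbits in $\Lambda(f)$ by the closed triangles they visit. By (G2), each orbit has boundedly many codes, so the resulting subshift has zero entropy. By submultiplicativity, for all maps close to $f$ taken together, the number of codes of length $2k+1$ of orbits near $\Lambda(f)$ is $O(\theta^{-k/2})$.

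For $p\in S\cap\Lambda(f)$, take small discs around $p$ and $f(p)$ with a very long return time. This is possible because $p$ is not periodic. Attach to $p$ two parameters in $\R^2$, which translate the central parts of these discs. Finitely many central parts cover $S\cap\Lambda(f)$. We get a smooth family of diffeomorphisms $\varphi_t$, with $\varphi_0=\id$, and maps $f_t=\varphi_t\circ f$.

Suppose that $t$ and $t'$ differ only in the two parameters attached to $p$, by vectors $\xi_0$ and $\xi_1$. Consider orbits of $f_t$ and $f_{t'}$ near $\Lambda(f)$ which pass near $p$ at time $0$ and have the same code for $|j|\le k$. Their difference satisfies a hyperbolic linear recursion. Its forcing terms are $\xi_0$ at time $0$, $\xi_1$ at time $1$, and terms at the distant returns. Solving it with the projections $\Pi^s,\Pi^u$ of the splitting at time $0$ gives
\[
x_0-x_0'=\Pi^s\xi_0-\Pi^uA_0^{-1}\xi_1+O(\eta|t-t'|)+O(\theta^k),
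\]
where $\eta$ is as small as we wish. The main term is a surjective linear function of $(\xi_0,\xi_1)$. So, for a given code, the parameters for which $x_0\in S$ have measure $O(\theta^k)$. Sum over the codes and let $k\to\infty$. For almost every small $t$, the complement of the basins of the sinks and sources of $f_t$ avoids $S$.

For such a $t$, this complement is a locally maximal hyperbolic set, near which $f_t$ is a diffeomorphism. Let $g$ be obtained by replacing $\varphi_t$ with a fine piecewise affine interpolation. Then $g$ is hyperbolic. By structural stability under Lipschitz-small perturbations, $g|\Lambda(g)$ is conjugate to the restriction of $f_t$ to this set. By hypothesis $g$ has zero entropy. In the spectral decomposition of a locally maximal hyperbolic set of zero entropy, every basic piece is a periodic orbit. Since $g$ has finitely many sinks and sources, its chain recurrent set is finite.
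\end{proof}

\textbf{Remark:} A hyperbolic map in our sense need not be structurally stable, because folds can persist in $\Lambda(f)$, as they do on the Lozi attractors. Our perturbations also increase the number of affine pieces. So the Main Theorem approximates every Lozi map, on any given square, by hyperbolic piecewise affine maps. It does not decide whether hyperbolicity is dense in the two-parameter Lozi family itself.

\appendix
\section{Appendix}

Here we prove Lemma \ref{generic}. Lift $f$ to the plane, and add to it a periodic map $u$ which is affine on each triangle. These maps $u$ form a finite-dimensional vector space. For a sequence of triangles in the plane, the linear parts become $A_i(u)=A_i(0)+B_i(u)$, with $B_i$ linear in $u$. There are countably many finite sequences of triangles and edges. So it is enough to show that each undesirable relation holds only on a null set of $u$.

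\medskip
\textbf{Condition (G1):} Let $\tau$ and $n$ be nonzero vectors. The polynomial $n\cdot A_{j-1}\cdots A_0\tau$ has leading part $n\cdot B_{j-1}\cdots B_0\tau$. Take $u=\phi\,a$, where $\phi$ is a scalar function and $n\cdot a\ne0$. If $\nabla\phi_i$ is the gradient of $\phi$ on the $i$-th triangle, the leading part becomes
\begin{equation}\label{lead}
(n\cdot a)\,(\nabla\phi_{j-1}\cdot a)\cdots(\nabla\phi_1\cdot a)\,(\nabla\phi_0\cdot\tau).
\end{equation}
This is a product of nonzero linear forms in $\phi$, so it is a nonzero polynomial. Taking $\tau$ tangent to one edge and $n$ normal to another shows that, for almost every $u$, no iterate of an edge has a piece parallel to an edge.

\medskip
\textbf{Condition (G2):} Replace $u$ by $u+c$, with $c\in\R^2$. Let $x_0$ run along an edge. The conditions that $x_i$ and $x_j$ lie on two given lines, with normals $n,n'$ and $0<i<j$, are two affine equations in $x_0$ and $c$. The coefficients of $c$ are the rows
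\[
n^{T}(I+A_{i-1}+\dots+A_{i-1}\cdots A_1),\qquad n'^{\,T}(I+A_{j-1}+\dots+A_{j-1}\cdots A_1).
\]
Their determinant has leading part
\[
\pm\det(B_{i-1}\cdots B_1)\ \big(n'\cdot B_{j-1}\cdots B_i\,n^\perp\big).
\]
Each $\det B_l$ is a nonzero polynomial, and the last factor is nonzero by \eqref{lead}. So for almost every $u$, the bad values of $c$ lie on a line.

\medskip
\textbf{Condition (G3):} Taking $n\perp\tau$ in \eqref{lead} excludes scalar blocks. For a block $T$ of length $j$, the polynomial $\det T$ has degree exactly $2j$, while $\mathrm{tr}\,T$ has degree at most $j$. So $\det T-1$ and $\det T\pm\mathrm{tr}\,T+1$ are nonzero polynomials. One of them vanishes whenever $T$ has an eigenvalue of modulus one.

\medskip
\textbf{The triangulation:} Overlay the given subdivision with a fine generic grid. Through each vertex draw a segment in a generic direction, up to the nearest edges. The faces are now convex, and at most $m+4$ edges meet at each vertex. In each face, draw a small circle around an interior point, and project the vertices of the face radially onto it. Join each vertex to its projection, and join consecutive projections. Split each resulting quadrilateral by a diagonal, always in the same sense, and triangulate the inner polygon by a zigzag. At most $3(m+4)$ edges now meet at any vertex. \qed

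\end{document}
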